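\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}{Construction}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Er}{E_{\mathrm{rel}}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\begin{document}

\title[The LSW limit beyond extinction and coalescence]
{The Lifshitz--Slyozov--Wagner limit of planar Mullins--Sekerka flow beyond extinction and coalescence}
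\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the planar Lifshitz--Slyozov--Wagner law from the Mullins--Sekerka equation for random initial data in arbitrarily large systems. Starting from discs with Poisson distributed centers and independent radii, every weak solution follows the mean-field law on bounded intervals of the ripening time scale as the area fraction tends to zero. No constraint is imposed on the shape of the particles or on their distances, so that they may vanish, collide and merge. The proof is a relative energy argument in which the extinction time of each particle and the local mean field are shifted dynamically.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the late stage of phase separation, large particles of the minority phase grow at the expense of small ones. Lifshitz and Slyozov~\cite{LS} and Wagner~\cite{W} described this Ostwald ripening by a transport equation for the size distribution, in which round particles interact through a single mean field. The planar case, relevant for thin films, involves a logarithmically slow time scale; see Marqusee~\cite{Mar}. The underlying model is the Mullins--Sekerka free boundary problem, and it is a long-standing question to justify the passage from this model to the LSW law.

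Two lines of work address it. Niethammer~\cite{N}, Niethammer and Otto~\cite{NO1}, and Niethammer and Vel\'azquez~\cite{NV} obtained mean-field limits in three dimensions for models in which the particles are constrained to be spheres or are replaced by monopoles. The planar result closest to ours is that of Niethammer and Otto~\cite{NO2}, for circular particles. Alikakos and Fusco~\cite{AF} and Alikakos, Fusco and Karali~\cite{AFK1,AFK2} removed the shape constraint and derived equations for the radii of finitely many well-separated, almost round particles, as well as continuum limits of these equations.

None of these works follows the free boundary problem through a collision. In a random system, however, overlapping pairs are present as soon as the number of particles exceeds the inverse volume fraction. One then has to work with weak solutions, for which energy is controlled only globally. The energy released by a few merging pairs could in principle deform the particles that are about to vanish, which would release more energy, and so on.

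Relative energies are well suited to this situation. Fischer, Hensel, Laux and Simon~\cite{FHLS} used them to prove weak-strong uniqueness for the Mullins--Sekerka equation while a smooth solution exists. For mean curvature flow, Fischer, Hensel, Marveggio and Moser~\cite{FHMM} carried the method through the extinction of a circle. They remove the non-integrable coefficient in the Gronwall estimate by shifting the reference solution dynamically, and, as in~\cite{FHLS}, they separate times of moderate dissipation from the others. We take both ideas from these papers and apply them to each particle of a large ensemble.

We show that every weak solution of the planar problem with Poisson initial data obeys the LSW law in the dilute limit, with no upper bound on the size of the system. To our knowledge, this is the first derivation of the law that allows for coalescence.

\section{Main result}

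We measure lengths in units of the initial radii. The large parameter is the mean distance $\ell$ between particles, so that the area fraction is of order~$\ell^{-2}$. Given a bounded open set $\Omega\subset\R^2$, which depends on~$\ell$, we put
\begin{gather*}
r_0:=\log\ell,\qquad r:=\frac{\ell}{\log\ell},\qquad \Lambda:=\log\frac r{r_0},\qquad N:=\frac{|\Omega|}{\ell^2},\\
n:=\Lambda^{1/2},\qquad b:=\ell\,n^{1/2},\qquad \xi:=\ell\,\Lambda^{1/2}.
\end{gather*}
Here $\xi$ is the screening length, and a square of side $b\ll\xi$ contains about $n$ particles. Measuring time in units of~$\Lambda$, the Mullins--Sekerka equation for the indicator function $\chi$ of the phase $E_t$ reads
\begin{equation}\label{MS}
\partial_t\chi=\Lambda\Delta u\ \text{ in }\Omega,\qquad u=\text{curvature of }\partial E_t\ \text{ on }\partial E_t.
\end{equation}

We write the planar LSW law in the variable $v=R^3$, continued to negative values after extinction. For a probability measure $\nu_0$ on $(0,\infty)$ it reads
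\begin{equation}\label{LSW}
\dot{\bar v}=3\big(m(t)\,\bar v_+^{1/3}-1\big),\qquad
m(t)=\frac{\langle v^{-1/3}\rangle_t}{\langle 1\rangle_t},\qquad
\langle\varphi\rangle_t:=\int_{(0,\infty)}\varphi\,d\nu_t,
\end{equation}
where $\nu_t$ is the image of $\nu_0$ under the flow of the differential equation. For a particle of initial radius $R_i^0$, let $\bar v_i$ be the solution with $\bar v_i(0)=(R_i^0)^3$, and set $\bar R_i:=(\bar v_i)_+^{1/3}$.

\begin{theorem}[LSW limit of weak solutions]\label{thm}
Let $\nu_0$ have a Lipschitz density with compact support in $(0,\infty)$, and fix $T<\infty$. For $\ell\to\infty$, consider initial sets $E_0\subset\Omega$ that are well-prepared in the sense of Definition~\ref{def:data}, with associated discs~$B_i$, and arbitrary weak solutions of~\eqref{MS} in the sense of Definition~\ref{def:weak}. Then
\begin{align}
\esssup_{t\in(0,T)}\frac1N\Big(\sum_i\big||E_t\cap B_i|-\pi\bar R_i^2(t)\big|+\big|E_t\setminus\textstyle\bigcup_iB_i\big|\Big)&\to0,\label{area}\\
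\esssup_{t\in(0,T)}\frac1N\Big(\sum_i\big|\mu_t(B_i)-2\pi\bar R_i(t)\big|+\mu_t\big(\Omega\setminus\textstyle\bigcup_iB_i\big)\Big)&\to0,\label{length}\\
\frac1{|\Omega|}\int_0^T\int_\Omega\min\{|u-m|,1\}\,dx\,dt&\to0.\label{field}
\end{align}
\end{theorem}

Thus all but a negligible fraction of the particles have the area and the perimeter of the disc predicted by~\eqref{LSW}, and there is almost no other material. The hypothesis on the data holds in the basic random model.

\begin{corollary}[Poisson data]\label{cor}
Assume that $|\{x\in\Omega:\dist(x,\partial\Omega)\le2\xi\}|=o(|\Omega|)$. Let $(z_j)$ be a Poisson process in $\Omega$ of intensity~$\ell^{-2}$, let $(R_j^0)^3$ be independent with law~$\nu_0$, and let $E_0:=\Omega\cap\bigcup_jB_{R_j^0}(z_j)$. Then \eqref{area}--\eqref{field} hold in probability, uniformly over all weak solutions starting from~$E_0$. The $B_i$ are discs of radius $r$ around all but $o(N)$ of the centers.
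\end{corollary}

Two comments are in order before we give the definitions.
\begin{itemize}[leftmargin=0.7cm]
\item The size of $\Omega$ is not bounded from above. The expected number of overlapping pairs in Corollary~\ref{cor} is of order $N/\ell^2$ and may be arbitrarily large. Since $\Lambda/\log\ell\to1$, one may equally well use $\log\ell$ as the unit of time.
\item The proof uses the logarithmic capacity of the plane, and we make no claim in three dimensions. It gives no rate of convergence. It also does not cover the solutions of~\cite{HS} in which velocity and curvature are described by two different potentials.
\end{itemize}

\begin{definition}[Weak solution]\label{def:weak}
A pair $\chi=\one_{E_t}\in C([0,T];L^1(\Omega))$, $u\in L^2(0,T;H^1(\Omega))$ is a \emph{weak solution} of~\eqref{MS} with initial set $E_0$ if the following holds.
\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
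\item For all $\varphi\in H^1(\Omega)$ and $t\in[0,T]$,
\[
\int_{E_t}\varphi\,dx-\int_{E_0}\varphi\,dx=-\Lambda\int_0^t\int_\Omega\nabla u\cdot\nabla\varphi\,dx\,ds.
\]
\item For a.e.\ $t$ there is an integral $1$-varifold in $\Omega$, with weight $\mu_t\ge|\nabla\chi(\cdot,t)|$, whose first variation in any direction $Y\in C^1_c(\Omega;\R^2)$ equals $\int_{E_t}\nabla\cdot(uY)\,dx$.
\item For a.e.\ $t$,
\[
\mu_t(\Omega)\le\mathsf E(t):=|\nabla\chi(\cdot,0)|(\Omega)-\Lambda\int_0^t\int_\Omega|\nabla u|^2\,dx\,ds.
\]
\end{enumerate}
\end{definition}

In smooth domains, sharp interface limits of the Cahn--Hilliard equation provide such solutions for all times; see Chen~\cite{Chen} for i) and iii), and R\"oger and Tonegawa~\cite{RT} for~ii). We use nothing beyond the definition.

\begin{definition}[Well-prepared data]\label{def:data}
The sets $E_0$ are \emph{well-prepared} if there are numbers $\eps=\eps(\ell)\to0$, families $\cQ$ of disjoint open squares of side $b$ in $\Omega$, and disjoint discs $B_i=B_r(z_i)$, each contained in one of the squares, such that:
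\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
\item the squares have distance at least $\xi$ from $\partial\Omega$, and $n\,\#\cQ=(1-o(1))N$;
\item $E_0\cap B_i=B_{R_i^0}(z_i)$ with $(R_i^0)^3\in\supp\nu_0$, and the area and the perimeter of $E_0$ in $\Omega\setminus\bigcup_iB_i$ are $o(N)$;
\item writing $i\in Q$ for $B_i\subset Q$, we have for all $Q\in\cQ$ and $x\in\R$
\[
\Big|\frac1n\#\{i\in Q:(R_i^0)^3>x\}-\nu_0((x,\infty))\Big|\le\eps.
\]
\end{enumerate}
\end{definition}

\paragraph{\textbf{Notation}}
Enlarging $\eps$, we assume $\eps\ge\Lambda^{-1/1000}$. The constants $c,C$ and those implicit in $\lesssim$ depend only on $\nu_0$ and~$T$. We will introduce parameters $\delta_0,K,\theta$, and constants $C_*$ may depend on these too. We write $o(N)$ for quantities whose quotient by $N$ tends to zero as $\ell\to\infty$, uniformly in~$t$, for fixed parameters.

We set $(\varphi,\psi)_\Lambda:=\Lambda\int_\Omega\nabla\varphi\cdot\nabla\psi$, with norm $\|\cdot\|_\Lambda$. The mean of $\varphi$ over a set $A$ is~$\varphi_A$, and its mean over $\partial B_s(z_i)$ is $\varphi_i(s)$. The definitions imply
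\begin{equation}\label{apriori}
|E_t|+\mu_t(\Omega)+\int_0^T\|u\|_\Lambda^2\,ds\lesssim N.
\end{equation}
We fix a smooth cutoff $0\le\zeta\le1$ with $\zeta=1$ at distance at least $\xi$ from $\partial\Omega$, $\zeta=0$ at distance at most $\xi/2$, and $|\nabla^j\zeta|\lesssim\xi^{-j}$ for $j=1,2$. Then $\|\zeta\|^2_\Lambda=o(N)$, and by conservation of area
\begin{equation}\label{layer}
\int_0^T|(u,\zeta)_\Lambda|\,ds+\int_{E_t}(1-\zeta)\,dx=o(N).
\end{equation}

\section{Overview of the strategy}

\subsection{Heuristics: Instability near extinction}
A disc in an ambient field $a$ obeys $R\dot R=a-1/R$. Near its extinction time $T_i$ we have $R^3\approx3(T_i-t)$, and the linearized equation has a coefficient of order $1/(T_i-t)$. As in~\cite{FHMM}, the unstable mode is a shift in time. It becomes neutral in the variable $v=R^3$.

A second shift comes from the field. If $a=m+w$, the area of every surviving particle changes to first order by $2\pi W$ with $W=\int_0^tw\,ds$, that is, $v$ changes by $3\bar RW$. Conservation of area then gives $-\xi^2\Delta W+2\pi\langle1\rangle_tW\approx0$. This screened equation controls $W$ independently of the size of~$\Omega$.

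Modulo these shifts, the relative energy is the isoperimetric deficit. For a small particle, the deficit enters the stability estimate with a singular coefficient, but with a favorable sign. In the plane this can be shown for all shapes, because $u$ is nearly constant on each particle.

\subsection{The reference solution}
The following facts are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:LSW}
System~\eqref{LSW} has a unique solution with $m\in L^\infty(0,T)$, and $m\ge0$ is Lipschitz. The flow is increasing in the initial value. The measures $\nu_t$ have uniformly bounded densities and supports, and $\langle v^{2/3}\rangle_t$ is constant. There are $v_1,c_1>0$ such that $\nu_t((v_1,\infty))\ge2c_1$, and $\dot{\bar v}\le-1$ whenever $\bar v\le v_1$.
\end{lemma}

Hence, for $x>0$, $0\le\gamma<1$ and intervals $J\subset[0,T]$,
\begin{equation}\label{time}
|\{t:|\bar v_i(t)|\le x\}|\lesssim x,\qquad\int_J|\bar v_i|^{-\gamma}\,dt\lesssim_\gamma|J|^{1-\gamma}.
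\end{equation}
By monotonicity of the flow, item iii) of Definition~\ref{def:data} holds at all times for $\bar v_i(t)$ and~$\nu_t$. This gives for each $Q\in\cQ$
\begin{gather}
\#\{i\in Q:|\bar v_i|\le x\}\lesssim nx\quad(x\ge\eps),\qquad\sum_{i\in Q}(|\bar v_i|+\eps)^{-2/3}\lesssim n,\label{count}\\
\sum_{i\in Q,\ \bar v_i>100\eps}\big(\bar R_i^{-1}-m\big)=O(n\eps^{2/3}),\label{neutral}\\
\sum_{i\in Q}\big(\bar R_i^2-(R_i^0)^2\big)=O(n\eps),\qquad\#\{i\in Q:\bar v_i>0\}=n\langle1\rangle_t+O(n\eps).\label{lln}
\end{gather}

\subsection{Construction of the dynamic shifts}
Let $\eta_i$ be equal to $1$ on $B_{r_0}(z_i)$, to $\Lambda^{-1}\log(r/|x-z_i|)$ on the rest of~$B_i$, and to $0$ elsewhere. Then $\|\eta_i\|_\Lambda^2=2\pi$ and $(\varphi,\eta_i)_\Lambda=2\pi(\varphi_i(r_0)-\varphi_i(r))$. We read off the size and the flux of the $i$-th particle by
\[
M_i:=\int_{E_t}\eta_i\,dx=:\pi R_i^2,\quad v_i:=R_i^3,\quad p_i:=\frac1{R_i},\quad y_i:=u_i(r_0)-u_i(r).
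\]
For any weak solution these satisfy the exact identities
\begin{equation}\label{exact}
\dot M_i=-2\pi y_i,\qquad\dot R_i=-p_iy_i,\qquad\dot v_i=-3R_iy_i
\end{equation}
as long as $M_i>0$. For $i\in Q$ we further put
\begin{gather*}
w_Q:=u_Q-m,\qquad h_i:=y_i+u_Q-p_i,\qquad\hat h_i:=\min\{|h_i|,1+|y_i|\},\\
X_i^2:=\frac\Lambda{2\pi}\int_{B_i}|\nabla u|^2,\qquad\rho_i^2:=X_i^2-y_i^2\ge0,\qquad d_i:=|\mu_t(B_i)-2\pi R_i|.
\end{gather*}
The quantity $h_i$ is the defect in the law $y_i=1/R_i-u_Q$ obeyed by a disc.

\begin{construction}[Shifts and stages]\label{con}
Fix $\delta_0\ll1\ll K$. Let $w_Q^K$ be the truncation of $w_Q$ to $[-K,K]$, and set
\[
W_Q(t):=\int_0^tw_Q^K\,ds,\qquad q_i:=v_i-\bar v_i-3\bar R_iW_Q\quad(i\in Q).
\]
Each particle carries a continuous nondecreasing function $\delta_i$, which bounds its shift, and passes through the following stages.
\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
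\item It is \emph{ordinary} until the first time at which $\bar v_i=100\delta_i$, where in this stage
\[
\delta_i(t):=\eps+\sup_{s\le t}|q_i(s)|+\sup_{s\le t}|W_Q(s)|^{3/2}.
\]
\item It then becomes \emph{terminal}, and $\dot\delta_i:=1+(\dot v_i+2)_+$.
\item It is \emph{discarded} at the first instant of the terminal stage at which $R_i\le4\delta_i$ or $\delta_i\ge\delta_0$.
\item A square $Q$ is discarded, with all its particles, when $Z_Q:=\sum_{i\in Q}\delta_i$ reaches $c_1v_1n/200$.
\end{enumerate}
After discarding, $\delta_i$ is kept constant. Particles and squares that are not discarded are \emph{active}. We set $Z:=\sum_QZ_Q$.
\end{construction}

We record some direct consequences. An ordinary particle satisfies
\begin{equation}\label{ord}
|v_i-\bar v_i|\le\delta_i+3\bar R_i\delta_i^{2/3}\le\bar v_i/2,\qquad\frac{|v_i-\bar v_i|}{\bar v_i}\lesssim\Big(\frac{\delta_i}{\bar v_i}\Big)^{2/3}.
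\end{equation}
A terminal particle satisfies $v_i+|\bar v_i|\lesssim\delta_i\le\delta_0$, since $\dot v_i\le\dot\delta_i$ and $|\dot{\bar v}_i|\lesssim1\le\dot\delta_i$. Hence $\eps\le R_i\lesssim1$ for all active particles, and~\eqref{count} gives in each square
\begin{equation}\label{sums}
\sum_{\text{ordinary}}p_i^2\lesssim n,\qquad\#\{\text{terminal}:\delta_i\le x\}\lesssim nx\quad(x>0).
\end{equation}
In an active square, a particle with $\bar v_i>v_1$ and $\delta_i<v_1/100$ is still ordinary. Therefore
\begin{equation}\label{many}
\#\{\text{ordinary}:\bar v_i>v_1\}\ge c_1n,\qquad n\sup_{s\le t}|W_Q|^{3/2}\lesssim Z_Q\lesssim n.
\end{equation}
Call a particle of an active square \emph{exceptional} if it is terminal, or if it is discarded and $\bar v_i>0$. If $\delta_0$ is small, an exceptional particle with $\delta_i\le\delta_0$ has $|\bar v_i|\lesssim\delta_i$. By~\eqref{time},
\begin{equation}\label{exc}
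|\{s\le t:i\text{ is exceptional at time }s\}|\lesssim\delta_i(t)/\delta_0.
\end{equation}

\subsection{The relative energy}
We set $G_i:=2\pi R_i$ for ordinary particles and
\[
G_i:=2\pi\big(1-\delta_i^{2/3}\big)\frac{(R_i-\delta_i)^2}{R_i}
\]
for terminal ones. The relative energy and the stray area are
\[
\Er:=\mathsf E-\sum_{\act}G_i,\qquad S:=\int_{E_t}\omega\,dx,\quad\text{where }\omega:=\zeta-\sum_{\act}\eta_i.
\]

\begin{lemma}[Coercivity]\label{lem:coer}
For a.e.\ $t$,
\[
\sum_{\act}d_i+\mu_t\big(\Omega\setminus\textstyle\bigcup_{\act}B_i\big)+\displaystyle\int\omega\,d\mu_t\lesssim\Er+o(N).
\]
\end{lemma}

\subsection{Time splitting: Regular and non-regular times}
Let $D:=\Lambda^{1/100}$. A time is \emph{regular} for the particle $i\in Q$ if
\[
\mu_t(B_i)\le D,\qquad|E_t\cap B_i|\le D,\qquad X_i^2\le D,\qquad|u_i(r)-u_Q|\le D^{-5}.
\]
Put $e_i:=\eps$ at regular times and $e_i:=\eps^{-2}$ otherwise. We have $|u_i(r)-u_Q|^2\lesssim\log\Lambda\int_Q|\nabla u|^2$. Thus Chebyshev's inequality and~\eqref{apriori} give
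\begin{equation}\label{esum}
\int_0^T\sum_ie_i\,dt\lesssim\eps N+\eps^{-2}N/D=o(N).
\end{equation}
The contribution of the first condition is bounded by $C\eps^{-2}N/D$ at each time, so no measurability of $\mu_t$ in $t$ is needed.

We say that $i\in Q$ is \emph{of type~I} if $|u_Q|\le p_i/25$ and $p_i/2\le y_i\le2p_i$, and \emph{of type~II} otherwise. The next lemma is the geometric core of the proof.

\begin{lemma}[One particle]\label{lem:one}
Let $i\in Q$ be active, drop the index~$i$, and put $a:=u_Q$ and $\Phi:=X^2-(p-a)y=\rho^2+yh$. For a.e.\ $t$ and large $\ell$ the following holds.
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=0.8cm]
\item For type~I, $\Phi\ge c(\rho^2+p|h|)-Ce$. For type~II, $X^2-py\ge cX^2-Ca^2-Ce$.
\item If $|a|\le K'$ and $\theta\in(0,1)$, then $\Phi\ge c\rho^2+\theta^{-1}\hat h-C(K',\theta)(d+e)$.
\item If the time is regular and $R^3\ge v_1/2$, then $|a|\lesssim1+X+d$.
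\end{enumerate}
\end{lemma}

\subsection{Stability estimates}
An active square is \emph{calm} if $|w_Q|\le K$, and \emph{agitated} otherwise. Put $s_i:=0$ for terminal particles of type~I and $s_i:=X_i^2$ for all other active particles. With $u^\perp:=u-\sum_{\act}y_i\eta_i$, the relative dissipation is
\[
\cD(t):=\int_0^t\Big(\|u^\perp\|_\Lambda^2+\sum_{Q\ \act}n(w_Q^K)^2+\frac1\theta\sum_{Q\text{ calm}}\sum_{i\in Q\ \act}\hat h_i+\sum_{Q\text{ agitated}}\sum_{i\in Q\ \act}s_i\Big)\,ds.
\]
Let
\[
\cX(t):=\esssup_{s\le t}\Er(s)_++\cD(t)+Z(t),
\]
and $\cX(t):=0$ for $t<0$. For a step size $\tau\in(0,1)$, we write $\Err(t)$ for any expression
\[
C_*\big(\tau^{1/3}\cX(t)+\cX(t-\tau)\big)+o(N)
\]
with $C_*$ independent of~$\tau$. Splitting the integrals at $t-\tau$ and using~\eqref{time}, we find for $0\le\gamma\le2/3$
\begin{equation}\label{volt}
\int_0^t\cX\,ds+\Big(\int_0^t\|u^\perp\|_\Lambda\,ds\Big)^2+\sum_i\int_0^t\delta_i|\bar v_i|^{-\gamma}\,ds\le\Err(t).
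\end{equation}

\begin{lemma}[Stray area]\label{lem:stray}
For $\theta_0\in(0,\frac12)$ and a.e.\ $t$,
\[
S(t)\lesssim\theta_0\Er(t)+\theta_0^{-2}\Big(\int_0^t\|u^\perp\|_\Lambda\,ds\Big)^2+\delta_0^{-1}Z(t)+o(N).
\]
\end{lemma}

\begin{proposition}[Relative energy estimate]\label{prop:E}
If $\delta_0$ is small, $K$ is large, and $\theta$ is small depending on~$K$, then for a.e.\ $t$
\[
\Er(t)+\cD(t)\lesssim\delta_0^{-1}Z(t)+\Err(t).
\]
\end{proposition}

\begin{lemma}[Screening]\label{lem:screen}
It holds $\int_0^t\sum_Qn|W_Q|\,ds\le\Err(t)$.
\end{lemma}

\begin{proposition}[Bound for the shifts]\label{prop:Z}
If $\delta_0$ is small, $K\ge\delta_0^{-4/3}$, and $\theta$ is small depending on $\delta_0$ and~$K$, then
\[
Z(t)\lesssim\delta_0^{4/3}\cD(t)+\Err(t).
\]
\end{proposition}

\section{Proof of the main theorem}

\textit{Step 1: Closing the estimates.}
Choose $\delta_0$, $K$ and $\theta$ in this order. As $\delta_0^{-1}\delta_0^{4/3}$ is small and $\Er\ge-o(N)$, Propositions~\ref{prop:E} and~\ref{prop:Z} give $\cX(t)\le\Err(t)$. For small $\tau$ this yields $\cX(t)\le C_*\cX(t-\tau)+o(N)$. After finitely many steps we obtain $\cX(T)=o(N)$.

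\textit{Step 2: Conclusion.}
Discarded squares contain at most $CZ=o(N)$ particles. In active squares, \eqref{ord} and the bounds for exceptional particles give $|v_i\one_{\act}-(\bar v_i)_+|\le C_*\delta_i^{2/3}$. By H\"older's inequality,
\[
\sum_i|R_i\one_{\act}-\bar R_i|=o(N).
\]
Now~\eqref{length} follows from Lemma~\ref{lem:coer}. By Lemma~\ref{lem:stray} and~\eqref{layer} we have $|E_t|-\sum_{\act}M_i=o(N)$, which gives~\eqref{area}. Finally, Poincar\'e's inequality and~\eqref{apriori} show that
\begin{equation}\label{poinc}
\ell^{-2}\int_0^T\sum_Q\int_Q|u-u_Q|^2\,dx\,dt\lesssim nN/\Lambda=o(N).
\end{equation}
Together with $\cD(T)=o(N)$, this proves~\eqref{field}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Consider the squares of a grid of mesh $b$ that lie in $\Omega$ at distance at least $\xi$ from $\partial\Omega$. Retain a center $z_j$ if $B_r(z_j)$ lies in such a square and no other center is within distance~$2r$. The expected number of centers lost in a square is at most $Cn(r^2/\ell^2+r/b)\lesssim n/\Lambda$.

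By the Kolmogorov--Smirnov bound, the supremum over $x$ in item iii) of Definition~\ref{def:data} therefore has expectation $O(n^{-1/2})$. Let $\cQ$ consist of the squares in which it is at most $\eps:=\Lambda^{-1/1000}$, and retain only their centers. The expected number of all other centers is $o(N)$. By Markov's inequality, $E_0$ is well-prepared, with deterministic error bounds, with probability tending to one. Theorem~\ref{thm} applies to every sequence of such data and solutions, which proves the claim.
\end{proof}

\section{Estimates for a single particle}

\subsection{Proof of Lemma~\ref{lem:coer}: Coercivity}
The function $\varphi:=\min\{\eta_i^{1/2},\Lambda\eta_i\}$ satisfies
\[
\varphi^2\ge\eta_i-\Lambda^{-2},\qquad\varphi\le1-\tfrac12(1-\eta_i),\qquad|\nabla\varphi|\le1/r_0.
\]
The sharp Sobolev inequality $2\sqrt\pi\|\chi\varphi\|_{L^2}\le|\nabla(\chi\varphi)|(\R^2)$ thus gives
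\[
\mu_t(B_i)-2\pi R_i\ge\frac12\int_{B_i}(1-\eta_i)\,d\mu_t-\frac C\Lambda\big(1+|E_t\cap B_i|\big).
\]
The last terms sum to $o(N)$. The claim follows from $G_i\le2\pi R_i$ and $\mu_t(\Omega)\le\mathsf E$.\qed

\subsection{Proof of Lemma~\ref{lem:one}: One particle}
We take $z_i=0$ and write $B:=B_i$. At non-regular times, (a) and (b) follow from $|y|\le X$, $p\le1/\eps$ and Young's inequality. We thus assume that the time is regular. In particular, $\|\nabla u\|_{L^2(B)}\lesssim(D/\Lambda)^{1/2}$.

We may also assume that $t$ is a Lebesgue point of $s\mapsto u(\cdot,s)\in H^1(\Omega)$. Then $u$ is harmonic in every disc in which $\chi(\cdot,t)=0$. Indeed, for a test function $\varphi\ge0$ supported there, $s\mapsto\int_{E_s}\varphi$ has a minimum at $s=t$, so that $(u,\varphi)_\Lambda=0$.

\textit{Step 1: Decomposition into pieces.}
The varifold is carried by a rectifiable set $\Gamma$ with $\mathcal H^1(\Gamma\cap B)\le D$. Consider the chords $B\cap\{x_1=s\}$ with $|s|<3r/4$. They meet $\Gamma$ for a set of $s$ of measure at most~$D$. On almost every other chord $\chi$ is constant, and the constant is~$1$ for a set of $s$ of measure at most $D/r$. The same holds for~$x_2$. We can therefore translate a grid of mesh $3D$ so that its lines meeting $B_{3r/4}$ correspond to density points of the complements of these exceptional sets.

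Let $P_j$ be the squares of this grid that meet $B_{r/2}$ and have $A_j:=|E_t\cap P_j|>0$. Denote their centers by~$x_j$, and put $\mu_j:=\mu_t(P_j)$ and $U_j:=u_{P_j}$. The isoperimetric inequality gives $\mu_j\ge2\sqrt{\pi A_j}$.

Approximate $\one_{P_j}$ by products of Lipschitz functions of one variable whose derivatives vanish on the exceptional sets. We may then test item ii) of Definition~\ref{def:weak} with $\one_{P_j}(x)(x-x_j)$ without boundary terms, and obtain Minkowski's identity
\[
\mu_j=2\int_{E_t\cap P_j}u\,dx+\int_{E_t\cap P_j}(x-x_j)\cdot\nabla u\,dx.
\]
By Poincar\'e's inequality, $|\mu_j-2A_jU_j|\lesssim D\sqrt{A_j}\,\|\nabla u\|_{L^2(B)}$. Consequently,
\begin{equation}\label{mink}
U_j=\big(1+O(D^{-10})\big)\frac{\mu_j}{2A_j}\ge\big(1-O(D^{-10})\big)\sqrt{\frac\pi{A_j}}.
\end{equation}
Comparing means of $u$ on dyadic scales, and using the definition of~$\eta_i$, we also have
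\begin{equation}\label{pieces}
|U_j-a|\lesssim X+1,\qquad M=\sum_j\eta_i(x_j)A_j+O(D/\Lambda).
\end{equation}
In the situation of (c), $\sum_jA_j\gtrsim1$. Hence $0<U_j\lesssim\mu_t(B)\lesssim1+d$ for some~$j$, which proves~(c).

\textit{Step 2: The nearest piece.}
If $|a|>p/25$, then (a) is immediate from Young's inequality. For the rest of the proof we may thus assume $|a|\le\max\{p,K'\}$.

Let $x_1$ be the center closest to the origin. Put $s:=\max\{r_0,|x_1|-3D\}$ and $g:=\Lambda^{-1}\log(r/s)\le1$. By~\eqref{pieces}, $g\gtrsim\eps^2/D$, and in particular $4s<r$. If $s>r_0$, then $\chi=0$ in~$B_s$. Thus $u_i(r_0)=u_i(s)$ in either case.

Let $\beta^2:=\frac\Lambda{2\pi}\int_{B_{4s}}|\nabla u|^2$ with $\beta\ge0$, and let $\alpha:=y/\sqrt g$. We claim that
\begin{equation}\label{two}
\alpha^2+\beta^2\le X^2,\qquad|U_1-a-y|\le\sqrt{1-g}\,\beta,\qquad U_1\ge\sqrt g\,p,
\end{equation}
each up to an additive error $O(D^{-5})$.

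Means of $u$ over the circles $\partial B_s(0)$, $\partial B_{4s}(0)$ and $\partial B_s(x_1)$ differ by $O(\|\nabla u\|_{L^2(B)})$. The first inequality follows by applying the Cauchy--Schwarz inequality to the radial derivative on $B\setminus B_{4s}$. For the second, do the same on $B_s(x_1)\setminus B_{r_0}(x_1)$, where $\log(s/r_0)=(1-g)\Lambda$. Then note that $U_1$ differs from the mean over $\partial B_{r_0}(x_1)$ by $O(\sqrt{\log\Lambda}\,\|\nabla u\|_{L^2(B)})$. The third inequality follows from~\eqref{mink} and $gA_1\le M+O(D/\Lambda)$.

Below, these errors are multiplied by factors of size at most~$D^2$. They therefore contribute $O(\eps)$, and we omit them. With $\alpha':=\sqrt{1-g}\,\alpha$, \eqref{two} gives
\begin{equation}\label{key}
\rho^2\ge\alpha'^2+\beta^2,\qquad\sqrt g\,p\le y+a+\sqrt{1-g}\,\beta.
\end{equation}

\textit{Step 3: Proof of} (a).
Consider type~I. If $h\ge0$, then $\Phi\ge\rho^2+ph/2$. If $h<0$, we insert $p=y+a+|h|$ into~\eqref{key} and get
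\[
\sqrt g\,|h|\le\sqrt{1-g}\,\beta+(1-\sqrt g)(y+|a|).
\]
We multiply by $\alpha$ and use $(1-\sqrt g)\alpha y\le\alpha'^2/2$ and $|a|\le2\alpha/25$. This yields
\[
y|h|\le\alpha'\beta+0.58\,\alpha'^2\le0.9\,\rho^2.
\]
Hence $\Phi\ge\rho^2/10\ge(\rho^2+y|h|)/20$.

For type~II, the cases $y\le0$ and $y>2p$ are immediate. It remains to treat $0<y<p/2$ with $|a|\le p/25$. By~\eqref{key},
\[
py=\alpha\sqrt g\,p\le\alpha\big(\sqrt g\,\alpha+\sqrt{1-g}\,\beta+|a|\big)\le\tfrac12(1+\sqrt g)X^2+|a|X.
\]
This suffices if $g\le0.9$. If $g>0.9$, then $X\ge y+\sqrt{1-g}\,\beta\ge0.9\,p$, so that $py\le0.62\,X^2$.

\textit{Step 4: Proof of} (b).
Let $X_0$ be large, depending on $K'$ and~$\theta$, and suppose first that $X\ge X_0$. For type~II, part (a) gives $\Phi\ge\frac c2X^2+\theta^{-1}(1+X)-Ce$. For type~I we have $|h|\lesssim p$ and $\rho^2+4p^2\ge X_0^2$. Either $p\ge C/\theta$, or $\rho^2\ge C|h|/\theta$. In both cases (b) follows from~(a).

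Now let $X\le X_0$. In the rest of this step, constants depend on $K'$ and~$\theta$. By \eqref{mink} and~\eqref{pieces}, all $A_j$ are bounded from below. By~\eqref{two}, $|py|=\sqrt g\,p|\alpha|$ is bounded. So $\Phi$, $\rho$ and $\hat h$ are bounded, and (b) is trivial unless $d$ is smaller than a constant of our choice. Since
\[
d\ge2\sqrt\pi\Big(\sum_j\sqrt{A_j}-\Big(\sum_jA_j\Big)^{1/2}\Big),
\]
there is then only one piece. Writing $A_1=\pi\varrho^2$, we get $R=\sqrt g\,\varrho$ and
\[
d\ge(\mu_1-2\pi\varrho)+2\pi\varrho(1-\sqrt g).
\]
Thus $1-g\le Cd$, and $|U_1-p|\le Cd$ by~\eqref{mink}. With~\eqref{two} and~\eqref{key} we conclude that $|h|\le C(d+\sqrt d\,\rho)$. As $y$ is bounded, Young's inequality gives $\Phi-\theta^{-1}|h|\ge\rho^2/2-Cd$.\qed

\section{Stability of the relative energy}

Let $t_i\in(0,\infty]$ be the time at which particle $i$ is discarded. If this happens by rule iii) of Construction~\ref{con}, then $R_i\lesssim\delta_i/\delta_0$ at that time. If a square is discarded, then $n\lesssim Z_Q$. Hence
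\begin{equation}\label{jumps}
\sum_{t_i\le t}\big(R_i(t_i)+M_i(t_i)\big)\lesssim\delta_0^{-1}Z(t).
\end{equation}

\subsection{Proof of Lemma~\ref{lem:stray}: Stray area}
Fix $t$ and tile the plane by unit squares $U$ with centers~$x_U$. Put $\omega_U:=\omega(x_U)$. Since $|\nabla\omega|\lesssim\Lambda^{-2}$, we have $S=\sum_U\omega_U|E_t\cap U|+o(N)$. The squares with $\omega_U<\Lambda^{-1/2}$ contribute $o(N)$.

If $|E_t\cap U|\le\theta_0^2$, the relative isoperimetric inequality gives $|E_t\cap U|\lesssim\theta_0\mu_t(U)$. By Lemma~\ref{lem:coer}, these squares contribute at most $C\theta_0\Er+o(N)$.

Call the remaining squares heavy, and let $S'$ be their contribution. There are at most $C\theta_0^{-2}N$ of them. We use the test function
\[
\psi(x):=\max_{U\text{ heavy}}\Big(\omega_U-\frac2\Lambda\log_+|x-x_U|\Big)_+.
\]
It satisfies $0\le\psi\le1$ and
\[
S'\le\int_{E_t}\psi\,dx,\qquad\|\psi\|_\Lambda^2\le4\pi\sum_{U\text{ heavy}}\omega_U\le4\pi\theta_0^{-2}S'.
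\]
The bump around $x_U$ has radius $e^{\omega_U\Lambda/2}\le\sqrt r$. Consequently, $\sum_i\psi_i(r)=o(N)$. If $x_U\in B_i$ and $i$ is active, the radius equals $(|x_U-z_i|/r_0)^{1/2}$. It follows that $\psi=0$ on $B_{r_0}(z_i)$ for all active~$i$.

The mean of $\psi$ over the initial disc $B_{R_i^0}(z_i)$ differs from $\psi_i(r_0)$ by at most $C\sqrt{\log\Lambda}\,\|\nabla\psi\|_{L^2(B_i)}$. Therefore $\int_{E_0}\psi=\sum_iM_i(0)\psi_i(r_0)+o(N)$.

We now insert $u=u^\perp+\sum_{\act}y_i\eta_i$ into item i) of Definition~\ref{def:weak}. By~\eqref{exact},
\begin{align*}
\int_{E_t}\psi
&=\int_{E_0}\psi-\int_0^t(u^\perp,\psi)_\Lambda\,ds-\sum_i\big(M_i(0)-M_i(t\wedge t_i)\big)\big(\psi_i(r_0)-\psi_i(r)\big)\\
&\le\sum_{t_i\le t}M_i(t_i)+\|\psi\|_\Lambda\int_0^t\|u^\perp\|_\Lambda\,ds+o(N).
\end{align*}
The claim follows from~\eqref{jumps} and Young's inequality.\qed

\subsection{Proof of Proposition~\ref{prop:E}: Relative energy estimate}\

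\textit{Step 1: The derivative of the relative energy.}
Write $\partial G_i/\partial R_i=2\pi(1-\gamma_i)$. Then $\gamma_i=0$ for ordinary particles, while for terminal ones
\begin{equation}\label{gamma}
\max\{\delta_i^{2/3},\delta_i^2p_i^2\}\le\gamma_i\le\tfrac14,\qquad|\partial G_i/\partial\delta_i|\lesssim1.
\end{equation}
When a particle becomes terminal, $G_i$ drops by $O(\delta_i)$. By~\eqref{jumps}, all jumps of $\Er$ and all terms containing $\dot\delta_i$ add up to $O(\delta_0^{-1}Z)$. As $\Er(0)=o(N)$, we obtain from~\eqref{exact}
\begin{multline}\label{balance}
\Er(t)+\int_0^t\Big(\Lambda\int_{\Omega\setminus\bigcup_{\act}B_i}|\nabla u|^2+2\pi\sum_{\act}\Psi_i\Big)\,ds\\
\le2\pi\int_0^tm\sum_{\act}y_i\,ds+C\delta_0^{-1}Z(t)+o(N),
\end{multline}
where
\[
\Psi_i:=X_i^2-\big((1-\gamma_i)p_i-m\big)y_i=\Phi_i-(w_Q-\gamma_ip_i)y_i.
\]
We estimate the sum of the $\Psi_i$ over one active square and write $w:=w_Q$.

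\textit{Step 2: Calm squares.}
For an ordinary particle, $y_i=p_i-m-w+h_i$ gives
\[
\Psi_i=\Phi_i+w^2-w(p_i-m)-wh_i.
\]
Let $\theta_1$ be a small constant depending only on $\nu_0$ and~$T$. Distinguishing the two cases in the definition of~$\hat h_i$, we find $|wh_i|\le\theta_1w^2p_i^2+C(K)\hat h_i$.

Next, \eqref{neutral} and~\eqref{ord} imply
\[
\Big|\sum_{\text{ordinary}}(p_i-m)\Big|\lesssim\sum_{\text{ordinary}}\frac1{\bar R_i}\Big(\frac{\delta_i}{\bar v_i}\Big)^{2/3}+\sum_{\substack{\text{exceptional}\\\bar v_i>100\eps}}\frac1{\bar R_i}+n\eps^{2/3}.
\]
By Young's inequality and~\eqref{count}, the product of this with $|w|$ is at most $\theta_1nw^2+C\Xi_Q+C_*n\eps^{2/3}$, where
\[
\Xi_Q:=\sum_{\text{ordinary}}(\delta_i/\bar v_i)^{4/3}+\#\{\text{exceptional}\}.
\]

For a terminal particle we claim that
\begin{equation}\label{alg}
(w-\gamma p)y\le\tfrac12\Phi_++C(w^2/\gamma+1).
\end{equation}
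If $0\le y\le4p$, the left-hand side is at most $4p(w-\gamma p)_+\le w^2/\gamma$. If $y>4p$, use $\Phi\ge\frac34y^2-|u_Q|y$. If $y<0$, use $\Phi\ge y^2+p|y|-|u_Q||y|$ and $\gamma\le\frac14$. This proves~\eqref{alg}. By \eqref{gamma} and~\eqref{sums}, $\sum_{\text{terminal}}1/\gamma_i\lesssim n\delta_0^{1/3}$.

We now apply Lemma~\ref{lem:one}(b) with $K'=K+\sup m$. By~\eqref{many}, the terms $w^2$ of the ordinary particles sum to at least $c_1nw^2$. By~\eqref{sums}, this absorbs all other multiples of $w^2$ if $\theta_1$ and $\delta_0$ are small. For $\theta$ small depending on~$K$, we obtain
\begin{equation}\label{calm}
\sum\Psi_i\ge c\Big(nw^2+\sum(\rho_i^2+\theta^{-1}\hat h_i)\Big)-C\Xi_Q-C_*\sum(d_i+e_i)-C_*n\eps^{2/3},
\end{equation}
where the sums run over the active particles of~$Q$.

\textit{Step 3: Agitated squares.}
Ordinary particles satisfy $\Psi_i\ge X_i^2/2-Cp_i^2$, and their $p_i^2$ sum to $O(n)$. For terminal particles we claim that
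\begin{equation}\label{F}
\Psi_i\ge c(\rho_i^2+s_i)-CF(\delta_i)-Ce_i,\qquad F(x):=\min\{|w|^{4/3}x^{-2/3},x^{-2}\}.
\end{equation}

For type~I, Lemma~\ref{lem:one}(a) reduces this to bounding $2p(w-\gamma p)_+$. If this term is not zero, then $\delta^2p^3\le|w|$ by~\eqref{gamma}, so it is at most $2|w|^{4/3}\delta^{-2/3}$. Since $|w|\lesssim p\le1/\delta$, it is also $O(\delta^{-2})$.

For type~II, we have $\Psi\ge cX^2-Cw^2-Ce$. This follows from Lemma~\ref{lem:one}(a) if $y\ge0$, and from Young's inequality if $y<0$. We also have $\Psi\ge X^2/2-C\delta^{-2}$. As $\min\{w^2,\delta^{-2}\}\le F(\delta)$, the claim~\eqref{F} follows.

Put $\bar w:=\min\{|w|,1/\eps\}$, so that $\bar w\ge K$ for large~$\ell$. By~\eqref{sums} and $\delta_i\ge\eps$,
\[
\sum_{\text{terminal}}F(\delta_i)\lesssim n\bar w.
\]
On the other hand, consider the at least $c_1n$ ordinary particles from~\eqref{many}. For large~$K$, Lemma~\ref{lem:one}(c) shows that each of them has $X_i\gtrsim|w|$, or $d_i\gtrsim|w|$, or is at a non-regular time. In all cases $K\bar w\lesssim X_i^2+C_*(d_i+e_i)$. For large $K$, this absorbs the errors $Cn\bar w$, and we get
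\begin{equation}\label{agit}
\sum\Psi_i\ge c\Big(nK^2+\sum(\rho_i^2+s_i)\Big)-C_*\sum(d_i+e_i).
\end{equation}

\textit{Step 4: Conclusion.}
We have
\[
\|u^\perp\|^2_\Lambda=\Lambda\int_{\Omega\setminus\bigcup_{\act}B_i}|\nabla u|^2+2\pi\sum_{\act}\rho_i^2.
\]
Hence the positive terms in \eqref{balance}, \eqref{calm} and~\eqref{agit} control $c\cD(t)$. By \eqref{time} and~\eqref{exc}, $\int_0^t\sum_Q\Xi_Q\,ds\lesssim\delta_0^{-1}Z(t)$. The terms with $d_i+e_i$ are bounded by $\Err(t)$, in view of Lemma~\ref{lem:coer}, \eqref{esum} and~\eqref{volt}.

It remains to treat the first term on the right of~\eqref{balance}. Between discarding times, $2\pi\sum_{\act}y_i=\dot S+(u,\zeta)_\Lambda$. At these times $S$ jumps upwards. Since $S\ge0$, and $m\ge0$ is Lipschitz, integration by parts and~\eqref{layer} give
\[
2\pi\int_0^tm\sum_{\act}y_i\,ds\le m(t)S(t)+C\int_0^tS\,ds+o(N).
\]
We apply Lemma~\ref{lem:stray} with $\theta_0$ so small that the term $\theta_0\Er(t)$ can be absorbed, and conclude by~\eqref{volt}.\qed

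\section{Bounds for the shifts}

\subsection{Proof of Lemma~\ref{lem:screen}: Screening}
Let $\lambda:=2\pi\langle1\rangle_t$, so that $1\lesssim\lambda\lesssim1$.

\textit{Step 1: The area in a square.}
For an ordinary particle, Taylor expansion of $v^{2/3}$ and $|q_i|\le\delta_i\le\bar v_i$ give
\[
M_i-\pi\bar R_i^2=2\pi W_Q+O\big(\delta_i\bar R_i^{-1}+W_Q^2\bar R_i^{-2}\big).
\]
For an exceptional particle we use $|W_Q|\le W_Q^2(|\bar v_i|+\eps)^{-2/3}+(|\bar v_i|+\eps)^{2/3}$. If $\delta_i\le\delta_0$, we also have
\[
M_i\one_{\act}+|\bar v_i|^{2/3}\lesssim\delta_i^{2/3}\lesssim\delta_i|\bar v_i|^{-1/3}.
\]
If $\delta_i>\delta_0$, the left-hand side is at most $C_*\delta_i$. The remaining particles of an active square are discarded and have $\bar R_i=0$. By \eqref{count} and~\eqref{many}, the terms with $W_Q^2$ sum to $O(Z_Q)$.

In a discarded square, $n(1+|W_Q|)\le C_*Z_Q$. Summing over all squares and using~\eqref{lln}, we find
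\begin{equation}\label{squares}
\sum_Q\Big||E_t\cap Q|-|E_0\cap Q|-n\lambda W_Q\Big|\le S+C_*\sum_i\delta_i\big(1+|\bar v_i|^{-1/3}\big)+o(N).
\end{equation}

\textit{Step 2: The screened equation.}
Let $k$ be a standard mollifier at the scale $b':=\ell\Lambda^{3/8}$, so that $b\ll b'\ll\xi$. At distance more than $b'$ from $\partial\Omega$, put
\[
w:=k*u-m,\qquad W:=\int_0^tw^K\,ds,\qquad J:=\int_0^t\one_{\{|w|>K\}}\nabla w\,ds,
\]
where $w^K$ is again the truncation. Mollifying the evolution equation and using $\xi^2=\Lambda\ell^2$, we get
\[
-\xi^2\Delta W+\lambda W=-f+\xi^2\nabla\cdot J,\qquad f:=\ell^2k*(\one_{E_t}-\one_{E_0})-\lambda W.
\]

We multiply by~$\zeta$ and regard the result as an equation for $\zeta W$ on~$\R^2$. The commutator terms are bounded by $C(KT+\xi\int_0^T|\nabla w|\,ds)$ and supported on a set of area $o(|\Omega|)$. By~\eqref{apriori}, their $L^1$ norm is $o(N)\ell^2$. The fundamental solution of $-\xi^2\Delta+\lambda$ has $L^1$ norm $O(1)$, and its gradient has $L^1$ norm $O(1/\xi)$. Hence
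\begin{equation}\label{yuk}
\ell^{-2}\|\zeta W\|_{L^1}\lesssim\ell^{-2}\|\zeta f\|_{L^1}+\ell^{-2}\xi\|\zeta J\|_{L^1}+o(N).
\end{equation}

\textit{Step 3: Conclusion.}
Since $b'\ll\xi$, \eqref{poinc} remains true with $w-w_Q$ in place of $u-u_Q$. Up to errors $o(N)\ell^2$ in $L^1(\supp\zeta)$, we may therefore replace $W$ by $\sum_QW_Q\one_Q$, or by the mollification of this function.

In $k*(\one_{E_t}-\one_{E_0})$, we may spread the mass in each square uniformly over that square. This costs $O(Nb/b')$ in~$L^1$. The area of $E_t$ outside the squares is at most $S+o(N)$. Thus $\ell^{-2}\|\zeta f\|_{L^1}$ is bounded by a multiple of the right-hand side of~\eqref{squares}.

For the last term of~\eqref{yuk} we use
\[
\ell^{-2}\xi\|\zeta J\|_{L^1}\le\int_0^t\Big(\Lambda\int_{\supp\zeta}|\nabla w|^2+\ell^{-2}\big|\{|w|>K\}\cap\supp\zeta\big|\Big)\,ds.
\]
The part $\sum_{\act}y_i\eta_i$ of $u$ contributes at most $C\Lambda(r/b')^2\sum_iy_i^2$ to the first term, which integrates to $o(N)$. The part $u^\perp$ contributes $O(\cD)$. Comparing $w$ with~$w_Q$, we bound the integral of the second term by $C(\cD+Z)+o(N)$.

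Finally, $S\le C_*\cX+o(N)$ by Lemma~\ref{lem:stray}. Altogether,
\[
\sum_Qn|W_Q|\le C_*\Big(\cX+\sum_i\delta_i|\bar v_i|^{-1/3}\Big)+o(N),
\]
and the claim follows from~\eqref{volt}.\qed

\subsection{Proof of Proposition~\ref{prop:Z}: Bound for the shifts}
The terminal stage starts with $v_i\lesssim\delta_i$, and $\dot v_i\le-2+(\dot v_i+2)_+$. Its duration is therefore bounded by a multiple of the initial value of $\delta_i$ plus the integral of $(\dot v_i+2)_+$. Hence
\begin{equation}\label{Zsplit}
Z(t)\lesssim\eps N+\sum_Qn\sup|W_Q|^{3/2}+\sum_i\sup|q_i|+\sum_i\int_{\text{terminal}}(\dot v_i+2)_+\,ds.
\end{equation}
Here the suprema are taken over the times $s\le t$ at which $Q$ is active and $i$ is ordinary, respectively. We estimate the three sums in turn.

\textit{Step 1: The shift of the field.}
By Young's inequality,
\[
\frac d{dt}|W_Q|^{3/2}\le\delta_0^{4/3}(w_Q^K)^2+C_*|W_Q|.
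\]

\textit{Step 2: Ordinary particles.}
In a calm square, \eqref{exact} gives
\begin{equation}\label{vdot}
\dot v_i=-3+3R_i(m+w_Q)-3R_ih_i,\qquad R_i|h_i|\le C(K)\hat h_i.
\end{equation}
Therefore
\[
\dot q_i=3(m+w_Q)(R_i-\bar R_i)-3R_ih_i-3\dot{\bar R}_iW_Q.
\]
We have $|\dot{\bar R}_i|\lesssim\bar R_i^{-2}$ and $|R_i-\bar R_i|\lesssim\min\{1,(\delta_i+|W_Q|)\bar R_i^{-2}\}$. This yields
\[
|\dot q_i|\le C(K)\hat h_i+\delta_0^{4/3}w_Q^2+C_*(\delta_i+|W_Q|)\bar R_i^{-2}.
\]
In an agitated square, we use~\eqref{exact} directly and obtain
\[
|\dot q_i|\lesssim X_i+K+|W_Q|\bar R_i^{-2}\lesssim K^{-1}(s_i+K^2)+|W_Q|\bar R_i^{-2}.
\]
By~\eqref{count}, the sum of $\bar R_i^{-2}$ over the ordinary particles of a square is $O(n)$.

\textit{Step 3: Terminal particles.}
For small $\delta_0$ we have $3R_i(m+1)\le1$. In a calm square, \eqref{vdot} thus gives
\[
(\dot v_i+2)_+\le C(K)\hat h_i+3R_i|w_Q|\one_{\{|w_Q|\ge1\}}.
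\]
There are $O(n\delta_0)$ terminal particles in the square, each of radius $O(\delta_0^{1/3})$. So the last terms sum to $O(\delta_0^{4/3}nw_Q^2)$.

In an agitated square, $(\dot v_i+2)_+\le2$ for type~I, and $(\dot v_i+2)_+\lesssim1+X_i$ for type~II. Both are $O(K^{-1}(s_i+K^2))$.

\textit{Step 4: Conclusion.}
We insert these bounds into~\eqref{Zsplit}. By \eqref{volt} and Lemma~\ref{lem:screen},
\[
Z(t)\lesssim\big(\delta_0^{4/3}+K^{-1}+C(K)\theta\big)\cD(t)+\Err(t).
\]
The choice of $K$ and $\theta$ gives the claim.\qed

\appendix
\section{The planar LSW system}\label{app}

We prove Lemma~\ref{lem:LSW}. Well-posedness for much more general data is due to Niethammer and Pego~\cite{NP}. We include an argument because we need the Lipschitz continuity of~$m$.

Let $f_0$ be the density of~$\nu_0$, and let $0\le m\le\bar m$ be a given field. The velocity in~\eqref{LSW} is at most $-1$ near $v=0$ and nondecreasing in~$v$. Hence the flow is well defined, increasing and expanding, so that $\nu_t$ has density at most $\|f_0\|_\infty$. In particular $\langle v^{-1/3}\rangle_t\le C_0$, with $C_0$ independent of~$m$.

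For $v>0$, the density of $\nu_t$ is
\[
f(t,v)=f_0(V(0))\exp\Big(-\int_0^tm(s)V(s)^{-2/3}\,ds\Big),
\]
where $V$ is the characteristic with $V(t)=v$. It satisfies $V(s)\ge c\min\{1,v+t-s\}$. Here and in the next two displays, constants may depend on~$\bar m$.

Consider a second field $0\le\tilde m\le\bar m$ and a second bounded, compactly supported density~$\tilde f_0$. Gronwall's inequality gives $|V-\tilde V|(s)\le C\int_s^t|m-\tilde m|$. Using the Lipschitz continuity of $f_0$ and Fubini's theorem, we obtain
\begin{equation}\label{stab}
|f-\tilde f|(t,v)\le C\|f_0-\tilde f_0\|_\infty+C\int_0^t(t-s)^{-2/3}|m-\tilde m|(s)\,ds.
\end{equation}
Fix $\kappa>0$ and take $\bar m:=C_0/\kappa$. By~\eqref{stab}, the map
\[
m\mapsto\frac{\langle v^{-1/3}\r_t}{\max\{\langle1\rangle_t,\kappa\}}
\]
is a contraction in an exponentially weighted supremum norm.

For its fixed point, and as long as $\langle1\rangle_t\ge\kappa$, we have
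\[
\frac d{dt}\langle v^{2/3}\rangle_t=2\big(m\langle1\rangle_t-\langle v^{-1/3}\rangle_t\big)=0.
\]
Let $R_{\max}$ be the largest radius. Then $\langle1\rangle_t\ge\langle v^{2/3}\rangle_0/R_{\max}^2$ and $\frac d{dt}R_{\max}^2\le2m\lesssim R_{\max}^2$, with constants independent of~$\kappa$. Thus $\langle1\rangle_t\gtrsim1$ on $[0,T]$, and the cutoff is inactive for small~$\kappa$. This proves existence and the bounds on $m$ and on the supports. Uniqueness follows from~\eqref{stab}. The constants $v_1$ and $c_1$ exist because $m$ and $R_{\max}$ are bounded and $\langle v^{2/3}\rangle_t$ is constant.

Finally, $f_0$ is Lipschitz and supported away from zero, so $\|f(h,\cdot)-f_0\|_\infty\lesssim h$ for small $h>0$. The field $m(\cdot+h)$ solves~\eqref{LSW} with initial density $f(h,\cdot)$. Hence~\eqref{stab} and Gronwall's inequality for weakly singular kernels give $|m(t+h)-m(t)|\lesssim h$.\qed

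\end{document}
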